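\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Singular intersections of two quadrics]
{Singular intersections of two quadrics\\ in six or more variables}
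\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for intersections of two
quadrics with a pair of conjugate singular points in $7$ or more variables,
and in $6$ variables when a certain determinant is not a square. The forms
need not be diagonal. As an application we estimate some quadratic
correlations among sums of two squares.
\end{abstract}

\maketitle

\section{Introduction}

Fix two integral quadratic forms $Q_1,Q_2$ in $\x=(x_1,\dots,x_n)$, and an
integral binary quadratic form $F$ which is irreducible over $\QQ$. This paper
concerns the variety $X\subset\PP^{n+1}$ given by
\begin{equation}\label{eq:X}
Q_1(\x)=F(y,z),\qquad Q_2(\x)=0.
\end{equation}
It is singular at the two conjugate points where $\x=\mathbf 0$. Writing
$V\subset\PP^{n-1}$ for the scheme $Q_1=Q_2=0$, we make the following
assumptions throughout.
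\begin{itemize}
\item[(H1)] We have $n\geq4$ and $Q_2$ is non-singular. If $n=4$ then
$\det Q_2$ is not a square.
\item[(H2)] $V$ is geometrically integral of dimension $n-3$.
\end{itemize}
Suppose that the singular locus of a complete intersection of two quadrics is
a pair of conjugate points, and that the line through them does not lie on the
variety. Then the variety can be put in the shape \eqref{eq:X}, with $Q_2$ and
$V$ non-singular.

Given a smooth compactly supported function $w:\RR^{n+2}\to\RR_{\geq0}$, put
$$
N_w(B)=\sum_{\substack{(\x,y,z)\in\ZZ^{n+2}\\ \text{\eqref{eq:X} holds}}}
w\left(\frac{(\x,y,z)}{B}\right).
$$
When $F=y^2+z^2$ this is essentially the sum
$$
S(B)=\sum_{\substack{\x\in\ZZ^n,\ Q_2(\x)=0\\ 2\nmid Q_1(\x)}}
r(Q_1(\x))W\left(\frac{\x}{B}\right)
$$
of Browning and Munshi, where $r$ counts representations as a sum of two
squares and $W$ is a smooth weight. They used the circle method to evaluate
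$S(B)$ when $n\geq7$ and $V$ is non-singular \cite{BM1}, and then for a special
family of diagonal forms with $n=6$ \cite{BM2}. Arala \cite{Ar} has treated
other definite forms $F$ when $n\geq8$. We shall deal with every $n\geq4$ and
every $F$, definite or not.

\begin{theorem}\label{t:main}
Assume \textup{(H1)} and \textup{(H2)}. Then there exists $\eta>0$, depending
only on the forms, such that
$$
N_w(B)=cB^{n-2}+O\left(\frac{B^{n-2}}{(\log B)^{\eta}}\right),
\qquad c=\sigma_\infty\prod_p\sigma_p.
$$
\end{theorem}

Here $\sigma_p$ is the volume of the set of solutions of \eqref{eq:X} in
$\ZZ_p^{n+2}$, and $\sigma_\infty$ is the integral of $w$ over the real
solutions, both with respect to the Leray form. The product is taken in
increasing order of $p$, and it converges absolutely if $n\geq5$. We have $c>0$
if $X$ has a non-singular point over each $\QQ_p$ and $w$ is positive at a
non-singular real solution. The proof allows us to impose the condition
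$2\nmid Q_1(\x)$, which only changes $\sigma_2$. So the theorem also gives an
asymptotic formula for $S(B)$.

We may approximate the unit ball of any norm on $\RR^{n+2}$ from above and
below by smooth weights, and then apply M\"obius inversion. For the associated
height $H$, and with $w$ the indicator function of the ball, this gives
$$
\#\{x\in X(\QQ):H(x)\leq B\}=\left(\frac{c}{2\zeta(n-2)}+o(1)\right)B^{n-2},
$$
a formula of the shape predicted by Manin and Peyre.

For a pair of quadratic forms, square-root cancellation on the minor arcs
suffices only when there are at least $9$ variables. For non-singular pairs this
threshold was recently reached by Kim and Yeon \cite{KY}, following work of
Munshi \cite{Mu} in $11$ variables and of Li, Rydin Myerson and Vishe \cite{LMV}
in $10$. Theorem~\ref{t:main} needs only $6$ variables, and this is the natural
end of the range. Indeed, if $n=3$, or if $n=4$ and $\det Q_2$ is a square, then
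extra powers of $\log B$ already appear when one counts the zeros of an
isotropic form $Q_2$.

There are two limitations. Our error term is weaker than the power savings of
\cite{BM1,BM2} in the cases treated there. Moreover, the singular points are
essential to the method, which says nothing about non-singular pairs. We also
note that the Hasse principle for these varieties goes back to
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CT}.

\medskip

In \cite{BM2} the case $n=6$ is applied to correlations of $r$ along four binary
linear forms. The case $n=5$ gives access to sparser correlations, in which one
of the four sums of two squares is replaced by a single square.

\begin{theorem}\label{t:corr}
Let $a,b$ be distinct non-zero integers, and let $f_1,f_2$ be non-proportional
non-singular integral ternary quadratic forms. Let $w_1,w_2$ be smooth
non-negative weights of compact support. Then each of
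$$
\sum_{m,h\in\ZZ}r(m)r(m+ah^2)r(m+bh^2)w_1\Big(\frac m{B^2},\frac hB\Big),
\qquad
\sum_{\uu\in\ZZ^3}r(f_1(\uu))r(f_2(\uu))w_2\Big(\frac{\uu}{B}\Big)
$$
equals $cB^3+O(B^3(\log B)^{-\eta})$, for some $\eta>0$, where $c$ is the
corresponding product of local densities.
\end{theorem}

To deduce this, take $F=y^2+z^2$ and let $(Q_1,Q_2)$ be
$$
(x_1^2+x_2^2+bx_5^2,\ x_1^2+x_2^2+ax_5^2-x_3^2-x_4^2)
\quad\text{or}\quad
(f_1,\ f_2-x_4^2-x_5^2).
$$
Then (H2) holds because $R[s,t]/(st-f)$ is a domain whenever $R$ is a domain and
$0\neq f\in R$. The first sum is an analogue for $r$ of the polynomial patterns
in the primes studied by Tao and Ziegler \cite{TZ}.

\medskip

We do not use the circle method. Our main new ingredient is that the values of
$Q_1$ on the zeros of $Q_2$ have level of distribution $\frac12$, with a loss of
only $(\log B)^\ve$. Zeros which are proportional modulo $d$ to a given point of
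$V$ correspond to zeros of size $B/d$ in a neighbour of $\ZZ^n$, in the sense of
Kneser \cite{Kn}. These can be counted as soon as $B/d$ is large, unless the
neighbour has a very short vector. Much of the work goes into showing that such
neighbours contribute little. Related lattices occur in the geometric sieve of
Browning and Heath-Brown \cite{BHB}.

The plan of treating the divisors near $B$ separately is due to Hooley
\cite{Ho}. It was combined with the geometry of numbers by Daniel \cite{Da} for
binary quartic forms, and it underlies the work of de la Bret\`eche and
Tenenbaum \cite{BT2} on Ch\^atelet surfaces. Those papers correspond to the
case $n=3$ and are the closest in method to ours. To pass from a genus of binary
forms to a single form we bound Hecke eigenvalues in absolute value, as
Woo~\cite{Woo} does.

\section{Preliminaries}\label{s:prelim}

In this section we state three estimates and deduce Theorem~\ref{t:main} from
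them. Implied constants may depend on $Q_1,Q_2,F,w$ and on $\ve>0$, which is
arbitrarily small. The letters $\delta$ and $A$ denote positive constants which
depend only on the forms and may change from line to line. We write $d\sim D$
for $D/2<d\leq D$.

Put $\ip{\x}{\y}=Q_2(\x+\y)-Q_2(\x)-Q_2(\y)$. The determinant of a quadratic
form will mean that of its polar form, defined in this way. Let $C$ be the cone
$Q_2=0$ with the origin removed. We may assume that $C(\QQ)\neq\emptyset$, since
otherwise $c=0$ and $N_w(B)\ll1$. By (H1), a rational subspace on which $Q_2$
vanishes has dimension at most $n-3$.

Let $E$ be the splitting field of $F$. We identify $F$ with $\kappa N_{E/\QQ}$
on a lattice $\mathfrak m\subset E$, for some $\kappa\in\QQ^\times$. Fix an
integer $q$ which is divisible by the discriminant of $E$ and by all primes up
to a sufficiently large constant. Then, for $p\nmid q$, the number
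$2\kappa\det Q_2$ is a $p$-adic unit, $\mathfrak m\otimes\ZZ_p$ is the maximal
order, and the reduction of $V$ is geometrically integral and lies in no
hyperplane. Let $\chi$ be the character of $E$, viewed modulo $q$, and put
$r_\chi=1*\chi$ and $\ZZ_q=\prod_{p\mid q}\ZZ_p$. For $N\neq0$ let $N^\flat$ be
the largest positive divisor of $N$ coprime to $q$. \emph{The letter $d$ always
denotes a positive integer coprime to $q$.}

For each place $v$ let $\mu_v$ be the measure on $C(\QQ_v)$ given by the Leray
form $\mathrm d\x/\mathrm dQ_2$. Put $\nu_p=\mu_p/\mu_p(\ZZ_p^n)$ and
$\fS=\prod_{p\nmid q}\mu_p(\ZZ_p^n)$. The factors of $\fS$ are $1+O(p^{-2})$ if
$n\geq5$, and $1+(\frac{\det Q_2}{p})p^{-1}+O(p^{-2})$ if $n=4$. Thus $\fS$
converges to a positive limit. Define
$$
\rho(d)=\prod_{p^k\|d}\nu_p\{\x\in\ZZ_p^n:p^k\mid Q_1(\x)\},
\qquad
\rho^+(d)=\frac{\#V(\ZZ/d\ZZ)}{d^{n-2}}.
$$

\begin{lemma}\label{l:local}
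For $t>0$, and uniformly in $v$, we have
$$
\mu_v\{\x:|\x|_v\leq1,\ |Q_1(\x)|_v\leq t\}\ll t^\delta.
$$
Moreover, for $p\nmid q$, both $f=\rho$ and $f=\rho^+$ satisfy
\begin{equation}\label{eq:shape}
f(p)=p^{-1}+O(p^{-3/2}),\qquad f(p^k)\ll p^{-3/2-\delta k}\quad(k\geq2).
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity it suffices to treat $|\x|_v\asymp1$ in the first part. Fix a
basis of $\QQ^n$ consisting of zeros of $Q_2$. For some member $\uu$ of this
basis, $a=\ip{\x}{\uu}$ satisfies $|a|_v\asymp1$. There are rational coordinates
in which $Q_2=ab-R(\z)$, and then $\mu_v$ is proportional to
$\mathrm da\d\z/|a|_v$. The polynomial $a^2Q_1(a,R(\z)/a,\z)$ is non-zero by
(H2), so the standard bound for its sublevel sets gives the claim.

Let $p\nmid q$. The primitive zeros lying above a point of $V(\ZZ/p^k\ZZ)$ have
$\mu_p$-measure $(1-1/p)p^{-k(n-2)}$, and the imprimitive zeros have
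$\nu_p$-measure $p^{2-n}$. Hence $\rho^+(p^k)\ll\rho(p^k)$ and
$\rho(p^k)=(1+O(1/p))\rho^+(p^k)+O(p^{-2})$. The Lang--Weil estimate now settles
$k=1$. A smooth point of $V(\ZZ/p\ZZ)$ has $p^{n-3}$ lifts modulo $p^2$, and each
of the $O(p^{n-4})$ singular points has at most $p^{n-2}$. Thus
$\rho(p^k)\leq\rho(p^2)\ll p^{-2}$ for $k\geq2$. We combine this with the bound
$\rho(p^k)\ll p^{-\delta k}$ from the first part.
\end{proof}

A multiplicative function $f$ which satisfies \eqref{eq:shape}, and is supported
on integers coprime to $q$, can be written as
\begin{equation}\label{eq:conv}
f(a)=\sum_{e\mid a}u(e)\frac ea,\qquad\text{with}\quad
\sum_e|u(e)|e^{\delta}<\infty.
\end{equation}
It follows that $\sum_{d\sim D}f(d)\ll1$, and that $\sum_{d\leq Y}\chi(d)f(d)$
differs from the associated Euler product by $O(Y^{-\delta})$.

Our first estimate is a sieve bound in the tradition of Wolke \cite{Wo} and of
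Nair and Tenenbaum \cite{NT}. It is proved in \S\ref{s:count}.

\begin{lemma}\label{l:sieve}
Let $f\geq0$ satisfy $f(ab)\leq\tau(b)^2f(a)$ for coprime $a,b$. Then, uniformly
in $f$ and $H\geq2$, we have
$$
\sum_{\substack{\x\in C(\ZZ),\ |\x|\leq H\\ Q_1(\x)\neq0}}f(Q_1(\x)^\flat)
\ll\frac{H^{n-2}}{(\log H)^{1-\ve}}\sum_{a\leq H}\frac{f(a)}a.
$$
If the sum is restricted by $Q_1(\x)^\flat\leq H^2/P$, with $P\geq1$, then the
bound may be multiplied by $P^{-\delta}+(\log H)^{-j}$, for any fixed $j$.
\end{lemma}

We shall apply this to Hooley's functions
$$
\Delta(a)=\max_{t>0}\sum_{\substack{e\mid a\\ t<e\leq2t}}1,\qquad
\Delta(a,\chi)=\max_{0<t\leq t'\leq2t}
\Big|\sum_{\substack{e\mid a\\ t<e\leq t'}}\chi(e)\Big|.
$$
Each grows by a factor of at most $\tau(b)$ when $a$ is multiplied by an integer
$b$ coprime to it. Theorems of Tenenbaum \cite{Te} and, for real non-principal
$\chi$, of de la Bret\`eche and Tenenbaum \cite{BT1} give
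\begin{equation}\label{eq:Delta}
\sum_{a\leq H}\Delta(a)\ll H(\log H)^\ve,\qquad
\sum_{a\leq H}\Delta(a,\chi)^2\ll H(\log H)^\ve.
\end{equation}

The second estimate is the level of distribution. For $P\geq2$, a \emph{weight
of complexity $P$} is a pair $(W,\Phi)$ of the following kind. The function
$W:\RR^n\to[0,P]$ is smooth and supported in a fixed ball, and its derivatives
of order at most $n$ are bounded by $P$. The function $\Phi:\ZZ_q\to[0,P]$ has a
period $M\leq P$ and is invariant under multiplication by squares of units. Put
$$
I(W,\Phi)=\int W\d\mu_\infty\int_{\ZZ_q^n}\Phi(Q_1)\prod_{p\mid q}\mathrm d\mu_p,
\qquad
S_d(B)=\sum_{\substack{\x\in C(\ZZ)\\ d\mid Q_1(\x)}}
W\Big(\frac\x B\Big)\Phi(Q_1(\x)).
$$

\begin{lemma}\label{l:level}
Let $(W,\Phi)$ have complexity $P$, and suppose that $W$ vanishes where $Q_1=0$.
Then for $1\leq D\leq B$ we have
$$
\sum_{d\leq D}\left|S_d(B)-I(W,\Phi)\fS\rho(d)B^{n-2}\right|
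\ll P^AB^{n-2}(\log 2B)^\ve\left(\frac DB\right)^{\delta}.
$$
\end{lemma}

The third estimate says that $Q_1(\x)$ rarely has a divisor close to $B$.

\begin{lemma}\label{l:middle}
Let $L=(\log B)^{1/(120n^3)}$. There are $O(B^{n-2}/L)$ vectors $\x\in C(\ZZ)$
with $|\x|\ll B$ and $Q_1(\x)\neq0$ for which $Q_1(\x)^\flat$ is a product of two
integers exceeding $B/L$.
\end{lemma}

These two lemmas are proved in \S\ref{s:level}. Since $L$ is such a small power
of $\log B$, we could not afford to lose even one whole logarithm in
Lemma~\ref{l:level}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $Q_1(\x)=0$ then $y=z=0$, and such solutions contribute $O(B^{n-3+\ve})$ by
Lemma~\ref{l:V} below. So let $\x\in C(\ZZ)$ with $|\x|\ll B$ and
$N=Q_1(\x)\neq0$. Write $U=\max\{2,B^2/N^\flat\}$ and
$$
R(\x)=\sum_{F(y,z)=N}w\left(\frac{(\x,y,z)}B\right).
$$
Let $\sigma_p(N)$ be the Leray volume of $\{(y,z)\in\ZZ_p^2:F(y,z)=N\}$. It is
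$O(1+v_p(N))$, it is invariant under squares of units, and for $p\nmid q$ we have
$$
\sigma_p(N)=\Big(1-\frac{\chi(p)}p\Big)\sum_{0\leq k\leq v_p(N)}\chi(p)^k.
$$
Put $\Phi(N)=\prod_{p\mid q}\sigma_p(N)$. (For $S(B)$ we multiply $R(\x)$ and
$\Phi$ by the indicator function of $2\nmid N$.) Let $W(\x)$ be the Leray
integral of $w(\x,\cdot)$ over the real conic $F=Q_1(\x)$. Rescaling this conic
to $F=\pm1$, we see that the derivatives of $W$ of order $j\geq0$ are
$O(|Q_1|^{-j}(1+|\log|Q_1||))$. In particular $W(\x/B)\Phi(N)\ll(\log U)^A$.
Fubini's theorem gives $I(W,\Phi)=\sigma_\infty\prod_{p\mid q}\sigma_p$.

We first replace $R(\x)$ by its average over the genus. Let $T$ be the norm one
torus of $E$, which has Tamagawa number $2$ (see \cite{On}). Suppose that $F=N$
has a rational solution $\alpha\in E$. Then
$R(\x)=\sum_{t\in T(\QQ)}\phi(t\alpha)$, where $\phi$ is the product of the
archimedean weight and the indicator function of
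$\mathfrak m\otimes\widehat\ZZ$. Poisson summation gives
$$
R(\x)=\frac12\sum_{\psi}\int_{T(\Ad)}\phi(t\alpha)\psi(t)\d t,
$$
the sum being over characters of $T(\Ad)/T(\QQ)$. Only those $\psi$ which are
trivial on the stabiliser of $\mathfrak m\otimes\widehat\ZZ$ contribute. If
$|\psi|$ denotes the archimedean frequency, then $O(1+t)$ of these have
$|\psi|\leq t$.

The trivial character contributes $\frac12W(\x/B)\prod_p\sigma_p(N)$. For the
others, two integrations by parts bound the real integral by
$O((1+|\psi|)^{-2}\log U)$, and the integral at $p\mid q$ is $O(\log U)$. The
primes $p\nmid q$ together give $O(f_\psi(N^\flat))$, where $0\leq f_\psi\leq\tau$
is multiplicative. Here $f_\psi(p)=0$ if $p$ is inert, and
$f_\psi(p)=|1+\tilde\psi(\mathfrak p)|$ if $p=\mathfrak p\bar{\mathfrak p}$
splits, where $\tilde\psi(\beta)=\psi(\beta/\bar\beta)$. Hence
\begin{equation}\label{eq:genus}
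R(\x)=\frac{W(\x/B)\Phi(N)r_\chi(N^\flat)}{2L(1,\chi)}
+O\Big((\log U)^A\sum_{\psi\neq1}\frac{f_\psi(N^\flat)}{(1+|\psi|)^2}\Big).
\end{equation}
If $F=N$ has no rational solution then $R(\x)$ and the main term both vanish, by
the Hasse principle for conics. So \eqref{eq:genus} holds in all cases.

For $\psi\neq1$ the Hecke character $\tilde\psi$ is non-trivial, by Hilbert's
Theorem 90, and it is trivial on the ideles of $\QQ$. Its $L$-function is
therefore entire, and is $O(1+|\psi|)$ on $[1,2]$ by convexity. Since
$|1+\zeta|\leq\frac32+\frac12\Re\zeta$ for $|\zeta|=1$, we obtain
$$
\sum_{a\leq H}\frac{f_\psi(a)}a
\ll(\log H)^{3/4}\left|L\Big(1+\frac1{\log H},\tilde\psi\Big)\right|^{1/4}
\ll(\log H)^{3/4}(1+|\psi|)^{1/4}.
$$
We now apply Lemma~\ref{l:sieve} to each dyadic range of $U$. This shows that the
error term in \eqref{eq:genus} contributes $O(B^{n-2}(\log B)^{\ve-1/4})$ in all.

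Next we truncate the weights. Let $L$ be as in Lemma~\ref{l:middle}, and let
$P=L^\theta$ for a small $\theta>0$. Fix a smooth even function
$\omega_0:\RR\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$.
Put $W'=W\omega_0(PQ_1)$. Let $\Phi'(N)=\Phi(N)$ if
$\prod_{p\mid q}p^{v_p(N)}\leq P$, and $\Phi'(N)=0$ otherwise. Then $(W',\Phi')$
has complexity $P^A$, and $I(W',\Phi')=I(W,\Phi)+O(P^{-\delta})$ by
Lemma~\ref{l:local}. The truncation only affects terms with $U\gg P$. Since
$\sum_{a\leq H}r_\chi(a)/a\ll\log H$, Lemma~\ref{l:sieve} shows that it costs
$O(B^{n-2}(\log B)^\ve P^{-\delta})$.

Suppose that $W'(\x/B)\Phi'(N)\neq0$ and put $Y=B/L$. Then
$N^\flat\geq B^2/P^2>Y^2$. Moreover $F$ represents $N$ over $\RR$ and over
$\ZZ_q$, so that $\chi(N^\flat)=1$ by Hilbert reciprocity. Pairing $d$ with
$N^\flat/d$ gives
$$
r_\chi(N^\flat)=2\sum_{\substack{d\mid N\\ d\leq Y}}\chi(d)
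+\sum_{\substack{d\mid N\\ Y<d<N^\flat/Y}}\chi(d).
$$
The last sum is $O(\Delta(N^\flat,\chi)\log L)$, and it is empty unless $\x$ is
counted in Lemma~\ref{l:middle}. By Cauchy's inequality, Lemma~\ref{l:sieve} and
\eqref{eq:Delta}, it contributes $O(B^{n-2}(\log B)^\ve L^{-1/2})$. By
Lemma~\ref{l:level}, the first sum contributes
$$
\frac{I(W',\Phi')\fS B^{n-2}}{L(1,\chi)}\sum_{d\leq Y}\chi(d)\rho(d)
+O\big(P^AL^{-\delta}B^{n-2}(\log B)^\ve\big).
$$
Finally, for $p\nmid q$ we have
$$
\sigma_p=\mu_p(\ZZ_p^n)\Big(1-\frac{\chi(p)}p\Big)\sum_{k\geq0}\chi(p)^k\rho(p^k)
=\mu_p(\ZZ_p^n)\big(1+O(p^{-3/2})\big).
$$
The main term is therefore $(c+O(P^{-\delta}))B^{n-2}$. The theorem follows on
taking $\theta$ small enough.
\end{proof}

\section{Analysis of $N(\La;L)$}\label{s:count}

Let $L\geq1$ and $P\geq2$. Let $\La\subset\QQ^n$ be a lattice on which $Q_2$ is
integer-valued, and which has a basis of vectors of length at most $P$. Let $W$
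be smooth and supported in $|\y|\leq P$, with all derivatives of order
$0,\dots,n$ bounded by $P$. Let $\phi:\La/M\La\to[-P,P]$ be invariant under
$(\ZZ/M\ZZ)^\times$, where $M\leq P$. We need to estimate
$$
N(\La;L)=\sum_{\y\in\La\cap C}W(\y/L)\phi(\y).
$$
For a fixed lattice and weight the asymptotic formula is due to Heath-Brown
\cite{HB1}. We require polynomial dependence on $P$, and so we give a direct
proof.

\begin{lemma}\label{l:count}
We have
$$
N(\La;L)=L^{n-2}\int W\d\mu_\infty
\int_{\La\otimes\widehat\ZZ}\phi\prod_p\mathrm d\mu_p+O(P^AL^{n-2-\delta}).
$$
\end{lemma}

We first record two bounds for a non-singular integral form $R$ in $s\geq2$
variables. Detecting the congruence with additive characters and using the usual
bound for Gauss sums, we have
\begin{equation}\label{eq:gauss}
\#\{\z\bmod p^k:p^k\mid R(\z)\}\leq(k+1)p^{k(s-1)}|\det R|_p^{-1/2}.
\end{equation}
Next, suppose that $R$ has coefficients at most $P$, and is anisotropic if $s=2$.
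Then, uniformly in $N\in\ZZ$,
\begin{equation}\label{eq:rep}
\#\{\z\in\ZZ^s:|\z|\leq PL,\ R(\z)=N\}\ll P^AL^{s-2+\ve}.
\end{equation}
To see this we diagonalise $R$ and fix $z_3,\dots,z_s$. The resulting equation
$c_1z_1^2+c_2z_2^2=N'$ has $O((PL)^\ve)$ solutions if $N'\neq0$. If $N'=0$ and
$s\geq3$, then $z_2$ and $z_3$ are determined up to sign by the other variables.

\begin{proof}[Proof of Lemma~\ref{l:count}]
The value $\phi(\y)$ depends only on the subgroup of $\La/M\La$ generated by
$\y$. So $\phi$ is a combination of $O(P^A)$ indicator functions of lattices
between $M\La$ and $\La$, with coefficients $O(P^A)$. We may therefore take
$\phi=1$.

By a theorem of Cassels \cite{Ca}, $Q_2$ has a zero in $\La$ whose coordinates
are $O(P^A)$. We split off a hyperbolic plane through it and diagonalise the
complement. By the product formula, the main term is unaffected by a rational
change of variables or a rescaling of $Q_2$. After replacing $P$ by a power of
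itself, we may thus assume that
$$
Q_2=ab-R(\z),\qquad \La\subset\ZZ^n,\qquad N=[\ZZ^n:\La]\leq P.
$$
Here $R$ is a diagonal integral form in $s=n-2$ variables with coefficients at
most $P$. It is anisotropic if $s=2$, by (H1).

Let $\eta=1/(8n)$. By \eqref{eq:rep} we may insert the factor
$\omega_0(a/L^{1-\eta})$ at a cost of $O(P^AL^{s-\eta+\ve})$. For fixed $a$, the
condition $(a,R(\z)/a,\z)\in\La$ depends only on $\z$ modulo $aN$. Let
$\gamma_a(\m)$ denote the normalised Fourier coefficients of its indicator
function. The function $\z\mapsto W((a,R(\z)/a,\z)/L)$ has $j$th derivatives
$O(P^AL^{j(\eta-1)})$. We apply Poisson summation in $\z$ and integrate by parts
$s+1$ times. This gives
\begin{equation}\label{eq:poisson}
L^s\sum_{a}\gamma_a(\mathbf0)\,\omega_0\Big(\frac a{L^{1-\eta}}\Big)J\Big(\frac aL\Big)
+O\Big(P^AL^{s+\eta(s+1)}\sum_{\m\neq\mathbf0}\frac1{|\m|^{s+1}}
\sum_{|a|\geq L^{1-\eta}}|\gamma_a(\m)|\Big),
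\end{equation}
where $J(t)=\int W(t,R(\z)/t,\z)\d\z$.

The coefficient $\gamma_a(\m)$ is a product of local factors. If $p^k\|a$, the
factor at $p$ is bounded by
$$
\gamma_p(k)=\operatorname{vol}\{\z\in\ZZ_p^s:(a,R(\z)/a,\z)\in\La\otimes\ZZ_p\}
\leq(k+1)p^{-k}|\det R|_p^{-1/2},
$$
and it equals $\gamma_p(k)$ when $\m=\mathbf0$. Scaling by units shows that this
volume depends only on $k$.

For $\m\neq\mathbf0$ let $M_\m=2N\det R\cdot\gcd(\m)$ if $s\geq3$, and
$M_\m=2N\det R\cdot R^*(\m)$ if $s=2$, where $R^*$ is the adjoint form. In both
cases $M_\m\neq0$. If $p\nmid M_\m$ and $k\geq1$, the local factor is
$$
p^{-k(s+1)}\sum_{t\bmod p^k}\ \sum_{\z\bmod p^k}e_{p^k}(tR(\z)+u\,\m\cdot\z),
$$
for some unit $u$. The terms with $p\mid t$ vanish and the others have modulus
$p^{ks/2}$. When $s=2$, evaluating the Gauss sums leaves a Ramanujan sum in $t$
at a unit, which has modulus at most $1$. So the local factor is at most
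$p^{-3k/2}$ in all cases. Writing $|a|=a_1a_2$ with $a_1\mid M_\m^\infty$ and
$(a_2,M_\m)=1$, we get
$$
\sum_{|a|\geq Y}|\gamma_a(\m)|
\ll P^AY^{-1/4}\sum_{a_1\mid M_\m^\infty}\frac{\tau(a_1)}{a_1^{3/4}}
\sum_{a_2}\frac1{a_2^{5/4}}\ll P^A|\m|^\ve Y^{-1/4}.
$$
The error term in \eqref{eq:poisson} is therefore $O(P^AL^{s-1/8})$.

For $p\nmid2N\det R$ we have $p\gamma_p(1)=1+O(1/p)$ if $s\geq3$, and
$p\gamma_p(1)=1+\chi_R(p)+O(1/p)$ if $s=2$. Here $\chi_R$ is the non-principal
character attached to $R$. Hence $a\gamma_a(\mathbf0)$ is the convolution of $1$,
or of $1*\chi_R$, with a function $u$ satisfying $\sum|u(e)|e^{-3/4}\ll P^A$. It
follows that
$$
\sum_{1\leq a\leq Y}a\gamma_a(\mathbf0)=\Gamma Y+O(P^AY^{3/4}),\qquad
\Gamma=\prod_p\Big(1-\frac1p\Big)\sum_{k\geq0}\gamma_p(k)\ll P^A.
$$
Since $\mathrm d\mu_v=\mathrm da\d\z/|a|_v$, we have
$\Gamma=\prod_p\mu_p(\La\otimes\ZZ_p)$ and
$\int W\d\mu_\infty=\int J(t)\d t/|t|$.

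The derivative of $\omega_0(a/L^{1-\eta})J(a/L)/a$ is $O(P^AL^{3\eta-2})$. By
partial summation the first term in \eqref{eq:poisson} is
$$
\Gamma L^s\int\omega_0(tL^\eta)J(t)\frac{\mathrm dt}{|t|}+O(P^AL^{s+3\eta-1/4}).
$$
The integrand in $J(t)$ is supported on $|R(\z)|\leq P|t|$, whence
$J(t)\ll P^A|t|^{1/2}$. We may thus remove $\omega_0$ with an acceptable error.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sieve}]
We prove both parts together, taking $P=1$ for the first. We may assume that $H$
is large and that $P$ is at most a fixed power of $\log H$. Put $N=Q_1(\x)$. If
$N^\flat\leq H^2/P$, then either $|N|\leq H^2/P^{1/2}$, or
$p^{v_p(N)}\geq P^\delta$ for some $p\mid q$. By Lemma~\ref{l:local}, the
conditions on $\x$ can therefore be majorised by a sum $\Psi$ of $O(1)$ terms
$W(\x/H)\Phi(N)$, each of complexity $O(P^A)$ and with
$I(W,\Phi)\ll P^{-\delta}$. Lemma~\ref{l:count} provides a constant $\theta>0$
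such that
\begin{equation}\label{eq:small}
\sum_{\substack{\x\in C(\ZZ)\\ d\mid N}}\Psi(\x)=Z\rho(d)+O(H^{n-2-4\theta})
\qquad(d\leq H^{3\theta}),
\end{equation}
with $Z\ll P^{-\delta}H^{n-2}$. We also use Landreau's inequality \cite{La}, in
the form
\begin{equation}\label{eq:landreau}
\tau(b)^4\ll\sum_{e\mid b,\ e\leq H^\theta}\tau(e)^A\qquad(b\ll H^2).
\end{equation}

Let $\log z=(\log H)/(\log\log H)^2$. Write $N^\flat=ab$, where $a$ is composed of
primes $p\leq z$ and $b$ of primes $p>z$. If $a>H^\theta$, then $a$ has a divisor
in $(H^{\theta/2},H^\theta]$. By \eqref{eq:small} and Rankin's trick, the number
of such $\x$ is
$$
\ll H^{n-2}(\log H)^A\exp\big(-\tfrac\theta2(\log\log H)^2\big).
$$
Moreover $f(N^\flat)\leq f(1)\tau(N^\flat)^2$, and
$\sum_\x\tau(N^\flat)^4\ll H^{n-2}(\log H)^A$ by \eqref{eq:small} and
\eqref{eq:landreau}. Cauchy's inequality shows that these $\x$ make an acceptable
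contribution.

If $a\leq H^\theta$ we use $f(N^\flat)\leq f(a)\tau(b)^2$ and \eqref{eq:landreau}.
For given $a$ and $e$ we count those $\x$ with $ae\mid N$ for which $N$ has no
prime factor $p\leq z$ with $p\nmid aq$. An upper bound sieve of level $H^\theta$
bounds their number by
$$
\ll Z\rho(a)\rho(e)\prod_{p\leq z,\ p\nmid aq}(1-\rho(p))+H^{n-2-3\theta}
\ll\frac{Z\rho(a)\rho(e)}{(\log H)^{1-\ve}}+H^{n-2-3\theta}.
$$
The last term contributes $O(f(1)H^{n-2-\theta+\ve})$ in all. As $e$ has no prime
factor up to $z$, we have
$\sum_e\tau(e)^A\rho(e)\ll(\log\log H)^{A}$.

It remains to show that $\sum_{a\leq H}f(a)\rho(a)\ll\sum_{a\leq H}f(a)/a$. Write
$a=a_1a_2$ with $a_1$ square-free, $a_2$ square-full and $(a_1,a_2)=1$. We expand
$\rho(a_1)$ by \eqref{eq:conv}, and use $f(a)\leq\tau(a_2e)^2f(a_1/e)$ for
$e\mid a_1$. The sums over $a_2$ and $e$ converge, and the lemma follows.
\end{proof}

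\section{Analysis of the lattices $\La_{d,\xi}$}\label{s:lattice}

Let $\xi\in V(\ZZ/d\ZZ)$. By Hensel's lemma, for each $p\mid d$ we may represent
$\xi$ by a primitive vector in $C(\ZZ_p)$, which we also call $\xi$. Let
$\La=\La_{d,\xi}\subset\QQ^n$ be the lattice with $\La\otimes\ZZ_p=\ZZ_p^n$ for
$p\nmid d$, and
$$
\La\otimes\ZZ_p=\ZZ_p\,\frac{\xi}{d}+\{\z\in\ZZ_p^n:d\mid\ip\xi\z\}
\qquad(p\mid d).
$$
Then $\det\La=1$, we have $d\ZZ^n\subset\La\subset d^{-1}\ZZ^n$, and $Q_2$ is
integer-valued on $\La$. For $p\nmid q$ the lattice $\La\otimes\ZZ_p$ is
unimodular with the same determinant as $\ZZ_p^n$. The two are therefore
isometric, and $\nu_p(\La\otimes\ZZ_p)=1$.

If $\x=\lambda\xi+d\z$ then $Q_2(\x)=\lambda d\ip\xi\z+d^2Q_2(\z)$. So, for
$p\mid d$ and primitive $\x\in C(\ZZ_p)$,
\begin{equation}\label{eq:class}
\x\in d\La\otimes\ZZ_p\iff
\x\equiv\lambda\xi\pmod{d\ZZ_p^n}\ \text{ for some unit $\lambda$}.
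\end{equation}
We count lattices according to their labels $(d,\xi)$. By Lemma~\ref{l:local}
there are $O(D^{n-2})$ of them with $d\sim D$. Their distortion will be measured
by
$$
K(\La)=\max\Big\{1,\max_{\mathbf0\neq\y\in\La}|\y|^{-1}\Big\},\qquad
K^*(\La)=\max\Big\{1,\max_{\y\in\La,\ Q_1(\y)\neq0}|\y|^{-1}\Big\}.
$$
Fix $c_0\in(0,1)$ so small that $|\ip{\y}{\y'}|<1$ whenever $|\y|,|\y'|\leq c_0$.
Then the vectors of $\La$ of length at most $c_0$ span a subspace on which $Q_2$
vanishes.

\begin{lemma}\label{l:single}
For $\La=\La_{d,\xi}$ and $L\geq1$ we have
$$
\#\{\y\in\La\cap C:|\y|\leq L,\ Q_1(\y)\neq0\}
\ll K(\La)^{n-4}K^*(\La)L^{n-2+\ve}.
$$
\end{lemma}

\begin{proof}
Put $K=K(\La)$. We prove the following claim by induction on $m$. Let $Q$ be a
non-singular integral form in $t_1,\dots,t_m$ in which $t_it_j$ has coefficient
$O(\lambda_i\lambda_j)$, where $\lambda_i\geq1/K$ and
$\lambda_1\cdots\lambda_m\ll1$. Then, outside $O(1)$ rational subspaces on which
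it vanishes, $Q$ has $O(K^{\max\{0,m-4\}}L^{m-2+\ve})$ integer zeros with
$t_i\ll L/\lambda_i$. If $m\leq2$ it has no such zeros.

The case $m\leq2$ is clear, so let $m\geq3$. As $\det Q\neq0$, there is a
permutation $\pi$ with $\lambda_i\lambda_{\pi(i)}\gg1$ for all $i$. Hence all
these products are $\asymp1$, and so is $\prod\lambda_i$. If $\lambda_1$ is the
least of the $\lambda_i$, it follows that $\lambda_i\ll1/\lambda_1$ for all $i$.
If $t_1^2$ occurs in $Q$, then every $\lambda_i\asymp1$ and we can use
\eqref{eq:rep}. Otherwise, for some $j\neq1$,
$$
Q=t_1(\beta t_j+\ell)+\gamma t_j^2+\ell't_j+Q',\qquad\beta\neq0,
$$
where $\ell,\ell',Q'$ involve only the remaining $m-2$ variables. Necessarily
$\lambda_1\lambda_j\asymp1$. We have $\beta^2Q=bb'+R$, with
$$
b=\beta t_j+\ell,\quad b'=\beta^2t_1+\gamma(b-2\ell)+\beta\ell',\quad
R=\gamma\ell^2-\beta\ell\ell'+\beta^2Q'.
$$
The form $R$ satisfies the hypotheses of the claim in the remaining variables.

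If there is a zero with $R\neq0$, then $1\leq|b|\ll\lambda_1L$, so that every
$\lambda_i\ll L$. There are then $O(L^{m-2})$ choices for the remaining
variables, and the equation $bb'=-R$ leaves $O(L^\ve)$ choices for $t_1,t_j$. If
$R=0$ then $b=0$ or $b'=0$. So each zero of $R$ gives $O(KL)$ zeros of $Q$, and
each subspace on which $R$ vanishes gives two on which $Q$ vanishes. The claim
follows.

We apply the claim to $Q_2$ in a Minkowski reduced basis of $\La$, with
$\lambda_i$ the lengths of the basis vectors. It remains to consider a subspace
$\Pi$ of dimension $j\leq n-3$ on which $Q_1$ does not vanish identically. Let
$\mathbf f_1,\dots,\mathbf f_j$ be a reduced basis of $\La\cap\Pi$, in order of
length. Then $Q_1$ is non-zero at some $\mathbf f_i$ or
$\mathbf f_i+\mathbf f_{i'}$, so that $2|\mathbf f_j|\geq1/K^*(\La)$. Thus $\Pi$
contributes
$$
\ll\prod_{i\leq j}(1+L/|\mathbf f_i|)\ll(KL)^{n-4}K^*(\La)L.\qedhere
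$$
\end{proof}

To show that distorted lattices are rare, we must know how many of the lattices
$d\La_{d,\xi}$ can contain a given zero, primitive or not.

\begin{lemma}\label{l:mult}
Let $\x\in C(\ZZ)$ be primitive and let $g\geq1$. The number of
$\xi\in V(\ZZ/d\ZZ)$ with $g\x\in d\La_{d,\xi}$ is zero unless
$d/(d,g)\mid Q_1(\x)$, and it is always
$$
\ll\tau(g)^Ag^{n-3}\prod_{p\mid g,\ p^2\nmid d}p^{-1}.
$$
\end{lemma}

\begin{proof}
The question is local. Let $p^k\|d$ and $p^v\|g$. If $k=0$ there is nothing to
prove, and if $v=0$ we use \eqref{eq:class}. Otherwise
$p^v\x=\lambda\xi+p^k\z$ with $p^k\mid\ip\xi\z$. It follows that
\begin{equation}\label{eq:orth}
v_p(\ip\xi\x)\geq2k-v.
\end{equation}
If $v<k$, it also follows that $\x$ is a unit multiple of $\xi$ modulo $p^{k-v}$.
This proves the first assertion. The form induced on $\x^\perp/\x$ is unimodular
of rank $n-2$. So \eqref{eq:gauss} gives
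\begin{equation}\label{eq:tangent}
\#\{\w\bmod p^j:Q_2(\w)\equiv\ip\x\w\equiv0\bmod p^j\}\leq(j+1)p^{j(n-2)}.
\end{equation}

Suppose that $v\leq k$. After scaling $\xi$ we may write $\xi=\x+p^{k-v}\w$. Then
$$
\ip\xi\x=p^{k-v}\ip\x\w=-p^{2(k-v)}Q_2(\w),
$$
so $\w$ is counted in \eqref{eq:tangent} with $j=v$. The residue of $\w$ modulo
$p^v$ determines $\xi$. Scaling $\xi$ by units congruent to $1$ modulo $p^{k-v}$
produces at least $\phi(p^v)$ different residues $\w$. Hence there are
$O(vp^{v(n-3)})$ points $\xi$.

Suppose that $v>k$, and let $j=\max\{0,2k-v\}$. By \eqref{eq:orth} and
\eqref{eq:tangent} there are $O(vp^{j(n-3)})$ choices for $\xi$ modulo $p^j$.
Each has $O(p^{(k-j)(n-2)})$ lifts to the smooth quadric modulo $p^k$. Since
$k(n-2)-j\leq v(n-3)$, we obtain the same bound as before.

Finally, we must save an extra factor $p$ when $k=1$. If $v\geq2$ it suffices
that $\#V(\ZZ/p\ZZ)\ll p^{n-3}$. If $v=1$, then \eqref{eq:orth} confines $\xi$ to
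a hyperplane section of $V$, which has $O(p^{n-4})$ points.
\end{proof}

\begin{lemma}\label{l:triples}
Let $D,H,G\geq1$. The number of triples $(d,\xi,\x)$ with
$$
d\sim D,\quad \x\in d\La_{d,\xi}\cap C,\quad|\x|\leq H,\quad
Q_1(\x)\neq0,\quad\gcd(\x)\geq G
$$
is $O(H^{n-2}(\log2H)^\ve G^{-1/4})$.
\end{lemma}

\begin{proof}
Write $\x=g\x'$ with $\x'$ primitive, and put $N=Q_1(\x')^\flat$. Factor
$g=g_1g_2g_3$ into coprime parts, where $g_3$ is the square-full part of $g$ and
$g_2$ is the product of the primes $p\|g$ with $p^2\mid d$. By
Lemma~\ref{l:mult} we have $g_2\mid N$. Given $g_1,g_2,g_3$ and $\x'$, the same
lemma leaves at most $\tau(g)\Delta(N)$ choices for $d$, and then
$O(g^{n-3+\ve}/g_1)$ choices for $\xi$.

Let $\sigma(N)=\sum_{e\mid N}e^{-1/2}$. Then $N$ has at most $G_2^{1/2}\sigma(N)$
divisors $g_2\sim G_2$. Since $\Delta(ea)\leq\tau(e)\Delta(a)$ for all $e$ and
$a$, \eqref{eq:Delta} gives
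$\sum_{a\leq H}\Delta(a)\sigma(a)/a\ll(\log2H)^{1+\ve}$. We sum over $\x'$ using
Lemma~\ref{l:sieve}, and obtain the bound
$$
\ll H^{n-2}(\log2H)^\ve\sum_{g_1G_2g_3\geq G}
g_1^{\ve-2}G_2^{\ve-1/2}g_3^{\ve-1}.
$$
Here $G_2$ runs over powers of $2$ and $g_3$ over square-full integers. The sum
still converges when the factor $(g_1G_2g_3/G)^{1/4}$ is inserted, and the lemma
follows.
\end{proof}

Let $\alpha(H)$ be the supremum, for $1\leq H'\leq H$, of $H'^{3-n}$ times the
number of primitive $\x\in C(\ZZ)$ with $Q_1(\x)=0$ and $|\x|\leq H'$. Put
$\alpha(H)=0$ for $H<1$. We claim that, for $D,K\geq1$,
\begin{align}
\#\{(d,\xi):d\sim D,\ K^*(\La_{d,\xi})\geq K\}
&\ll D^{n-2}(\log2D)^\ve K^{2-n},\label{eq:E*}\\
\#\{(d,\xi):d\sim D,\ K(\La_{d,\xi})\geq K\}
&\ll D^{n-2}\big((\log2D)^\ve K^{2-n}+\alpha(D/K)K^{3-n}\big).\label{eq:E}
\end{align}
We may assume that $K\geq1/c_0$, so that the short vectors lie on $C$. Then
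\eqref{eq:E*} is the case $H=D/K$, $G=1$ of Lemma~\ref{l:triples}.

For \eqref{eq:E} it remains to count the lattices with a shortest vector $\y$
such that $Q_1(\y)=0$ and $|\y|\leq1/K$. Write $\y=g\x/d$ with $\x\in\ZZ^n$
primitive. Since $d\x\in\La_{d,\xi}$, and $\y$ is primitive in this lattice, we
have $g\mid d^2$. Moreover $|\x|\leq D/(gK)$. By Lemma~\ref{l:mult} the number of
such lattices is
$$
\ll\alpha(D/K)\Big(\frac DK\Big)^{n-3}
\sum_{d\leq D}\ \sum_{g\mid d^2}\tau(g)^A\prod_{p\mid g,\ p^2\nmid d}p^{-1}.
$$
The inner sum is multiplicative in $d$. It is $1+O(1/p)$ at $p$ and $O(k^A)$ at
$p^k$. So the double sum is $O(D)$, which proves \eqref{eq:E}.

The usual dimension growth estimates for a variety of degree $4$ lose too much
to be used for $\alpha(H)$. Instead we feed \eqref{eq:E} back into itself.

\begin{lemma}\label{l:V}
We have $\alpha(H)\ll(\log2H)^\ve$ for $H\geq1$.
\end{lemma}

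\begin{proof}
Consider the primitive $\x\in C(\ZZ)$ with $Q_1(\x)=0$ and $|\x|\leq H$. When
$n\geq5$, call $\x$ \emph{exceptional} if it lies in a subspace $\Pi$ of dimension
$n-3$, on which $Q_1$ and $Q_2$ vanish, and which is spanned by integer vectors of
length at most $H$. Each such $\Pi$ contains $O(H^{n-3}/\det(\Pi\cap\ZZ^n))$ of our
vectors.

These $\Pi$ are rational points on the variety of linear spaces of codimension
one in $V$. This variety has dimension at most $1$. Otherwise the spaces through a
general point would cover $V$, and $V$ would be linear. Any irreducible curve of
such spaces covers $V$, and so has Pl\"ucker degree at least $4$. Indeed, a general
plane meets $V$ in four points, which lie on distinct members of the curve, and
meeting the plane is a hyperplane condition. A curve of degree at least $4$ has
$O(t^{1/2+\ve})$ rational points of height at most $t$, by \cite[Theorem~3]{HB2}
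and a projection. Hence $\sum_\Pi1/\det(\Pi\cap\ZZ^n)$ converges, and there are
$O(H^{n-3})$ exceptional vectors.

Let $D=c_1H$, where $c_1=2q/c_0$. For each non-exceptional $\x$, and each of the
$\gg D$ values $d\sim D$, \eqref{eq:class} gives a lattice $\La=\La_{d,\xi}$
containing $\x/d$. Moreover $|\x/d|\leq c_0$. For a given $\La$, the vectors $\x/d$
that arise span a subspace $\Pi$ on which $Q_2$ vanishes, so that
$\dim\Pi\leq n-3$.

We claim that there are $O(K(\La)^{n-4})$ of these vectors. If $n=4$ there are at
most two, as $\x$ is primitive. In general their coordinates in a reduced basis
of $\La\cap\Pi$ are $O(K(\La))$, which suffices if $\dim\Pi\leq n-4$. If $n\geq5$
and $\dim\Pi=n-3$, then they are zeros of the non-zero form $Q_1|_\Pi$, and the
claim again follows.

Let $K_0\geq c_1$. Summing \eqref{eq:E} over dyadic $K\geq K_0$, we find that the
number of non-exceptional $\x$ is
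$$
\ll\frac1D\sum_{d\sim D}\sum_\xi K(\La_{d,\xi})^{n-4}
\ll H^{n-3}\left(K_0^{n-4}+(\log2H)^\ve+\frac{\alpha(H)}{K_0}\right),
$$
with an implied constant independent of $K_0$. The same holds for every
$H'\leq H$. Hence $\alpha(H)\ll K_0^{n-4}+(\log2H)^\ve+\alpha(H)/K_0$, and we
conclude by taking $K_0$ to be a large constant.
\end{proof}

\begin{lemma}\label{l:skew}
For $D,K\geq1$ we have
$$
\sum_{\substack{d\sim D,\ \xi\in V(\ZZ/d\ZZ)\\ K(\La_{d,\xi})>K}}
K(\La_{d,\xi})^{n-4}K^*(\La_{d,\xi})\ll D^{n-2}(\log2D)^\ve K^{-1/(n-2)}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:E*}, \eqref{eq:E} and Lemma~\ref{l:V}, the lattices with
$K(\La)\sim K_1$ and $K^*(\La)\sim K_2$ contribute
$$
\ll D^{n-2}(\log2D)^\ve K_1^{n-4}K_2\min\{K_1^{3-n},K_2^{2-n}\}.
$$
The sum over dyadic $K_2$ is dominated by $K_2\asymp K_1^{(n-3)/(n-2)}$, and is
$O(D^{n-2}(\log2D)^\ve K_1^{-1/(n-2)})$. We then sum over dyadic $K_1>K$.
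\end{proof}

\section{Analysis of $S_d(B)$}\label{s:level}

We can now prove the two remaining lemmas of \S\ref{s:prelim}. Throughout this
section we write $\mathcal L=(\log2B)^\ve$.

\begin{proof}[Proof of Lemma~\ref{l:level}]
Put $L=B/D$ and $c'=I(W,\Phi)\fS\ll P^2$. Let $S_d^*(B)$ be the part of $S_d(B)$
in which $\x$ is primitive at every $p\nmid q$, and let
$$
\rho^*(d)=\prod_{p\nmid q}\nu_p\{\x\in\ZZ_p^n\text{ primitive}:d\mid Q_1(\x)\}.
$$
We first show that
\begin{equation}\label{eq:prim}
\sum_{d\leq D}|S_d^*(B)-c'\rho^*(d)B^{n-2}|\ll P^AB^{n-2}\mathcal LL^{-\delta}.
\end{equation}
By dyadic summation it suffices to treat $d\sim D$.

For $\La=\La_{d,\xi}$ and square-free $k$ coprime to $q$, put
$\La_k=\La\cap(k/d)\ZZ^n$. This lattice contains $k\La$. Define
$$
S(\La_k)=\sum_{\y\in\La_k\cap C}W\Big(\frac{d\y}B\Big)\Phi(Q_1(\y)),\qquad
\nu(\La_k)=\prod_{p\nmid q}\nu_p(\La_k\otimes\ZZ_p).
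$$
We have $\Phi(Q_1(d\y))=\Phi(Q_1(\y))$. So \eqref{eq:class} and M\"obius inversion
give
\begin{equation}\label{eq:mobius}
S_d^*(B)=\sum_\xi\sum_k\mu(k)S(\La_k),\qquad
\rho^*(d)=d^{2-n}\sum_\xi\sum_k\mu(k)\nu(\La_k).
\end{equation}
Let $Z\geq1$ be a parameter. We divide the terms into three classes.

Suppose first that $K(\La)>Z$. Here we keep the sums over $k$ intact. They lie in
$[0,S(\La)]$ and $[0,1]$, respectively. By Lemmas~\ref{l:single} and
\ref{l:skew}, these lattices contribute
$$
\ll P^2B^{n-2}\mathcal LL^\ve Z^{-1/(n-2)}
$$
to \eqref{eq:prim}.

Suppose next that $K(\La)\leq Z$ and $k>Z$. A vector $\x=d\y$ is counted for at
most $\tau(\gcd(\x))$ such values of $k$, and only if $\gcd(\x)>Z$. By
Lemma~\ref{l:triples}, the terms $S(\La_k)$ contribute
$O(P^2B^{n-2}\mathcal LZ^{-1/5})$.

To bound the terms $\nu(\La_k)$, let $p\mid k$. If $p\nmid d$ then
$\nu_p(\La_k\otimes\ZZ_p)=p^{2-n}$. If $p\mid d$ then $\La_k\otimes\ZZ_p$ does not
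contain $\xi/d$, so it is a proper sublattice of the unimodular lattice
$\La\otimes\ZZ_p$. Its zeros therefore reduce into a hyperplane section of a
smooth quadric, and $\nu_p(\La_k\otimes\ZZ_p)\ll1/p$. Thus
$$
\sum_{k>Z}\nu(\La_k)\leq Z^{-1/4}\sum_kk^{1/4}\nu(\La_k)
\ll Z^{-1/4}\prod_{p\mid d}(1+Ap^{-3/4}).
$$
The function $\rho^+(d)\prod_{p\mid d}(1+Ap^{-3/4})$ satisfies \eqref{eq:shape}.
So these terms contribute $O(P^2B^{n-2}Z^{-1/4})$.

Finally, suppose that $K(\La)\leq Z$ and $k\leq Z$. Since $\det\La=1$, the lattice
$\La_k$ has a basis of vectors of length $O(Z^n)$. Lemma~\ref{l:count} gives
$$
S(\La_k)=c'\nu(\La_k)(B/d)^{n-2}+O\big((PZ)^AL^{n-2-\delta}\big).
$$
There are $O(ZD^{n-2})$ such terms. Taking $Z$ to be a small power of $L$, we
obtain \eqref{eq:prim}.

It remains to restore the imprimitive vectors, and again we may suppose that
$d\sim D$. Writing $d_g=d/(d,g^2)$, we have
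$$
S_d(B)=\sum_{(g,q)=1}S^*_{d_g}(B/g),\qquad
\rho(d)=\sum_{(g,q)=1}g^{2-n}\rho^*(d_g).
$$
For each of the $\tau(g^2)$ values of $(d,g^2)$, the integer $d_g$ determines $d$
and lies in a dyadic interval. By \eqref{eq:prim}, the terms with $g\leq L^{1/2}$
contribute
$$
\ll P^A\mathcal L\sum_g\tau(g^2)(B/g)^{n-2}(g/L)^\delta
\ll P^AB^{n-2}\mathcal LL^{-\delta}.
$$
For $g>L^{1/2}$ we estimate the two sides separately. Each $\x$ is counted for at
most $\tau(g^2)\Delta(Q_1(\x)^\flat)$ values of $d$, and
$\sum_{d\sim D}\rho^*(d_g)\ll\tau(g^2)$. By Lemma~\ref{l:sieve} and
\eqref{eq:Delta}, these terms contribute
$$
\ll P^2\mathcal L\sum_{g>L^{1/2}}\tau(g^2)(B/g)^{n-2}
\ll P^2B^{n-2}\mathcal LL^{-1/4}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:middle}]
We adapt Erd\H os's argument for the multiplication table problem. Put
$\ell=\log\log B$ and $\omega_2(a)=\sum_p\min\{2,v_p(a)\}$. We have
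$\frac32\log\frac32-\frac12>\frac1{10}$. So Lemma~\ref{l:sieve}, applied with
$f=(3/2)^{\omega_2}$, shows that only $O(B^{n-2}(\log B)^{-1/10})$ of our vectors
satisfy $\omega_2(Q_1(\x)^\flat)>\frac32\ell$. By Lemma~\ref{l:count}, only
$O(B^{n-2}/L)$ of them satisfy $\gcd(\x)>L$. We discard both sets.

For the remaining vectors, write $Q_1(\x)^\flat=d'd''$ with $B/L<d',d''\ll BL$.
Since $\omega(d')+\omega(d'')\leq\omega_2(d'd'')$, we may assume that
$\omega(d')\leq\frac34\ell$. Write $\x=g\x'$ with $\x'$ primitive and $g\leq L$,
and put $d=d'/(d',g^2)$. Then
$$
d\mid Q_1(\x'),\qquad B/L^3<d\ll BL,\qquad\omega(d)\leq\tfrac34\ell.
$$
By \eqref{eq:class}, $\x'/d$ lies in some $\La_{d,\xi}$, and it has length
$O(L^3)$.

By \eqref{eq:conv} and the bound
$\sum_{a\leq t}(3/4)^{\omega(a)}\ll t(\log2t)^{-1/4}$, the number of relevant
lattices with $d\sim D$ is
$$
\ll D^{n-2}\Big(\frac43\Big)^{3\ell/4}\sum_{d\sim D}
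\Big(\frac34\Big)^{\omega(d)}\rho^+(d)\ll D^{n-2}(\log B)^{-1/30},
$$
since $\frac14-\frac34\log\frac43>\frac1{30}$. We apply Lemma~\ref{l:single} to
each lattice, and use Lemma~\ref{l:skew} for those with $K(\La)>K$. The number of
$\x'$ that arise from $d\sim D$ is then
$$
\ll D^{n-2}L^{3(n-2)+\ve}
\left(K^{n-3}(\log B)^{-1/30}+\mathcal LK^{-1/(n-2)}\right).
$$
Choose $K=(\log B)^{1/(30(n-2))}$, and sum over dyadic $D\ll BL$ and over
$g\leq L$. The total is
$$
\ll B^{n-2}L^{4n-1}(\log B)^{-1/(30n^2)}=B^{n-2}/L.\qedhere
$$
\end{proof}

\end{document}
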